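\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\eps{\varepsilon}
\def\d{{\rm d}}
\def\R{\mathbb{R}}
\def\X{{\mathcal X}}
\def\J{{\mathbf J}}
\def\LL{{\mathcal L}}
\def\II{\mathrm{II}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Uniqueness of weak Schr\"odinger maps]
{Uniqueness of weak Schr\"odinger maps into K\"ahler manifolds
at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study weak solutions of finite energy to the Schr\"odinger map equation from
$\R^d$ into an arbitrary compact K\"ahler manifold. For $d\geq3$, we prove that
they are unique among maps which are continuous in time with values in the
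critical space $\dot H^{d/2}$, whatever their size and with no auxiliary
space-time bound. Continuity is not needed if the critical norm is small.

For $d\geq 2$ and $s>d/2$, uniqueness holds among solutions which are merely
bounded in $\dot H^s$; in the plane this range is optimal. The proofs rest on a
logarithmic $L^2_tL^\infty_x$ estimate for the gradient, which we show to hold
for every weak solution in these classes.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $\X$ be a compact K\"ahler manifold with complex structure $\J$, and let
$I$ be a time interval. A Schr\"odinger map is a solution $u:I\times\R^d\to\X$ of
\begin{equation}\label{P}\tag{P}
\begin{cases}
\partial_tu=\J(u)\,\nabla_j\partial_ju, & x\in\R^d,\ t\in I,\\
u(t_0,x)=u_0(x), & x\in\R^d,
\end{cases}
\end{equation}
where $\nabla_j$ is the covariant derivative along $u$ and $j$ is summed from $1$
to $d$. When $\X=\mathbb S^2$, this is the Landau--Lifshitz equation
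$\partial_tu=u\times\Delta u$ of an isotropic ferromagnet. The equation is
invariant under $u\mapsto u(\lambda^2t,\lambda x)$, so that the critical Sobolev
space is $\dot H^{d/2}$.

The Cauchy theory of \eqref{P} begins with Sulem, Sulem and Bardos \cite{SSB},
who constructed local smooth solutions and global weak solutions for the sphere.
Local smooth solutions for K\"ahler targets are due to Ding and Wang \cite{DW} and
to McGahagan \cite{McG}. For data which are small in $\dot H^{d/2}$, global
solutions were obtained by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} for the
sphere, and by Li \cite{Li1,Li2} for compact K\"ahler targets; see also
\cite{DM}. In this critical theory the estimates are proved for smooth solutions,
and rough solutions are defined as their limits. This does not exclude other weak
solutions with the same regularity and the same data.

The known uniqueness results which do not rely on an approximation require more
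derivatives. The energy method of \cite{DW,McG} works above $H^{d/2+1}$. In the
plane, Shimizu \cite{Shi} proved uniqueness for continuous maps into the sphere
which are bounded in $\dot H^1\cap\dot H^2$. Kato and Koch \cite{KK} treated the
system satisfied by $\nabla u$ in the Coulomb gauge, at a regularity corresponding
to $u\in H^s$ with $s>7/4$. Weak-strong uniqueness with respect to a smooth solution
is studied in \cite{JS,DS}. For wave maps, by contrast, unconditional uniqueness at
the critical regularity was proved in dimensions $d\geq4$ by Masmoudi and Planchon
\cite{MP}.

This article has two purposes. The first is to show that weak solutions disperse.
Let $d\geq 2$, $s\geq d/2$ and $s>1$. We prove in Theorem \ref{ThReg} that every
weak solution with $\nabla u\in C(I;H^{s-1})$, $I$ compact, obeys
\begin{equation}\label{log}
\int_I\|\nabla u_{\leq N}(t)\|_{L^\infty}^2\,\d t=o(\log N),\qquad N\to\infty,
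\end{equation}
where $u_{\leq N}$ is the part of $u$ at frequencies below $N$. The second is
Theorem \ref{ThUn}, which states that such a solution is determined by its value
at one time. Thus uniqueness is unconditional in the critical space for all $d\geq3$,
and in all subcritical spaces for $d=2$, for data of any size and for every compact
K\"ahler target. We do not treat the case $d=2$, $s=1$ (see Subsection \ref{ss61}),
nor the existence of solutions.

To pass from \eqref{log} to uniqueness we use the argument of Yudovich \cite{Yud}.
It was combined with Strichartz estimates by Burq, G\'erard and Tzvetkov \cite{BGT},
and applied to \eqref{P} in \cite{Shi}. Most of the work goes into \eqref{log}.
No dispersive norm of a weak solution is known to be finite, so the usual continuity
argument is not available. We estimate the frequency $N$ on intervals of length
$\tau N^{-2}$, where the bound is elementary if $\tau$ is small, and prove that
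the same bound survives each doubling of $\tau$. For a general target the equation
is not a conservation law, and it is the condition $s>1$ which pays for the
influence of the higher frequencies.

Several of our tools are borrowed. Frequency dependent time intervals appear in
\cite{BGT,KT}. Frequency envelopes, and frames transported from one scale to the
next, are due to Tao \cite{Tao1,Tao2}; we use a linear mollification where the caloric
gauge of \cite{Tao2,BIKT} uses the harmonic map heat flow. The bilinear estimate
comes from the identity of Planchon and Vega \cite{PV}, which was applied to
Schr\"odinger maps in \cite{Smi,Dod,DM}.

\subsection*{Plan of the paper.}
Section \ref{s2} is devoted to the linear Schr\"odinger equation. In Section \ref{s3}
we define weak solutions and find the equation of each dyadic piece in a moving frame.
The dispersive estimate is proved in Section \ref{s4}, and the two theorems in
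Section \ref{s5}. Section \ref{s6} discusses optimality and planar domains with
a corner.

\subsection*{Notation.}
In Sections \ref{s2}--\ref{s4} we take $s=d/2$ if $d\geq3$ and $1<s\leq\frac32$ if
$d=2$. We fix an integer $L\geq s+3$ and set
$$
\sigma=\min\{s-1,\tfrac12\},\qquad \beta=\frac\sigma2,\qquad r=\frac d\beta,\qquad
\theta=\frac\sigma s,\qquad \delta=\frac\theta{20}.
$$
We write $\LL=\partial_t-i\Delta$, $x=(x_1,x')$ and $L^pL^q=L^p_tL^q_x$. The letters
$k,l,M,N,\Lambda$ denote powers of two, at least equal to $1$. Let $\chi$ be smooth
and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. We put
$u_{\leq\lambda}=\chi(D/\lambda)u$, $u_{>\lambda}=u-u_{\leq\lambda}$, and
$u_N=u_{\leq N}-u_{\leq N/2}$ for $N\geq2$. The spectrum of a function is the support
of its Fourier transform in $x$.

A \emph{multiplier at scale $N$} is an operator $T=\psi(D/N)$, with $\psi$ in a fixed
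bounded subset of $C_c^\infty(\R^d)$. Let $W_N$ be the convolution with
$N^d\langle Nx\rangle^{-d-1}$. For $k\lesssim N$ we have
\begin{equation}\label{W}
\begin{gathered}
|T\phi|\lesssim W_N|\phi|,\qquad W_kW_N|\phi|\lesssim W_k|\phi|,\\
W_k|\phi|(y)\lesssim\langle N(x-y)\rangle^{d+1}W_k|\phi|(x).
\end{gathered}
\end{equation}
By Minkowski's inequality, an estimate of a product which is uniform under translations
of each factor remains true when operators $W_k$ are applied to the factors. We use
this fact and \eqref{W} without comment.

\section{Estimates for the linear Schr\"odinger equation}\label{s2}

In this section $J=[t_J,t_J']$ is an interval of length at most $1$. Functions take
their values in a finite dimensional Hermitian space.

\subsection{Waves}
For $\iota=1,\dots,d$ and $R\geq2$, let
$$
\Sigma_N^\iota(R)=\big\{\xi:\ |\xi|\leq RN,\ |\xi_\iota|\geq N/(2Rd)\big\}.
$$
If $g\in W^{1,1}(J;L^2)$ has spectrum in $\{|\xi|\leq8N\}$, we set
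\begin{align*}
\|g\|_{S_N}&=\|g\|_{L^\infty L^2}+N^{1+\beta-s}\|g\|_{L^2L^r},\\
[g]_{N,J}^2&=\|g\|_{S_N}^2+\int_J\!\int (W_N|g|)\,|\LL g|.
\end{align*}
The quantity $[g]_{N,J}$ is finite, invariant under translations in $x$, and increasing
in $J$. If $J_1,J_2$ are adjacent, then
$[g]_{N,J_1\cup J_2}^2\leq 4[g]^2_{N,J_1}+4[g]^2_{N,J_2}$. By Bernstein's inequality,
\begin{equation}\label{L2Linf}
\|g\|_{L^2L^\infty}\lesssim N^{s-1}[g]_{N,J}.
\end{equation}
We call $g$ an \emph{$(N,\iota)$-wave} if its spectrum lies in $\Sigma^\iota_N(8)$.

\begin{lemma}\label{dual}
Let $T$ be a multiplier at scale $N$ supported in $\Sigma_N^\iota(8)$. Assume that
$\|G\|_{L^1L^2}\leq1$ or that $N^{s-1-\beta}\|G\|_{L^2L^{r'}}\leq1$. Then the solution
of $\LL\varphi=TG$, $\varphi(t'_J)=0$, satisfies $[\varphi]_{N,J}\lesssim1$.
\end{lemma}

\begin{proof}
The dispersive estimate and Bernstein's inequality give
$$
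\|e^{it\Delta}T\|_{L^{r'}\to L^r}\lesssim\min\{N^2,|t|^{-1}\}^{d/2-\beta}.
$$
The integral of the right side over $|t|\leq1$ is $O(N^{2(s-1-\beta)})$. Indeed
$d/2-\beta>1$ if $d\geq3$, while the integral is bounded if $d=2$. Young's inequality
then controls the Duhamel operator from $L^2L^{r'}$ to $L^2L^r$. The same bound for
$TT^*$ shows that $e^{it\Delta}T:L^2\to L^2L^r$ has norm $O(N^{s-1-\beta})$. The remaining
cases follow by duality and Minkowski's inequality. Hence $\|\varphi\|_{S_N}\lesssim1$,
and H\"older's inequality bounds $\iint (W_N|\varphi|)|TG|$.
\end{proof}

\subsection{A bilinear estimate}
The next lemma is the Planchon--Vega estimate \cite{PV}, with source terms.

\begin{lemma}\label{bil}
Let $f$ be an $(N,\iota)$-wave, and let $g\in W^{1,1}(J;L^2)$ have spectrum in
$\{|\xi|\leq8k\}$, where $k\leq N$. Then
$$
\big\||f||g|\big\|_{L^2L^2}\lesssim k^{s-\frac12}N^{-\frac12}[f]_{N,J}[g]_{k,J}.
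$$
\end{lemma}

\begin{proof}
If $8k>N/(32d)$, this follows from \eqref{L2Linf}. Otherwise we may assume that
$\iota=1$ and that $f,g$ are scalar. Consider the functions of $(t,x_1)$
\begin{gather*}
\rho_f=\int|f|^2\,\d x',\qquad p_f=2\,\mathrm{Im}\int\bar f\partial_1f\,\d x',\\
\varsigma_f=\int\big(4|\partial_1f|^2-\partial_1^2|f|^2\big)\,\d x',
\end{gather*}
and their analogues for $g$. The balance laws of mass and momentum read
\begin{align*}
\partial_t\rho_f+\partial_1p_f&=2\,\mathrm{Re}\int\bar f\,\LL f\,\d x',\\
\partial_tp_f+\partial_1\varsigma_f&=2\,\mathrm{Im}\int
\big(\overline{\LL f}\,\partial_1f+\bar f\,\partial_1\LL f\big)\,\d x'.
\end{align*}
The right sides have $L^1(J\times\R)$ norms $O([f]_{N,J}^2)$ and $O(N[f]_{N,J}^2)$
respectively. We differentiate in time the functional
$$
\iint_{x_1>y_1}\big(p_f(x_1)\rho_g(y_1)-\rho_f(x_1)p_g(y_1)\big)\,\d x_1\d y_1 .
$$
Both the functional and the time integral of the source terms are
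$O(N[f]_{N,J}^2[g]_{k,J}^2)$. What remains of the derivative is
$$
\int(\varsigma_f\rho_g+\rho_f\varsigma_g-2p_fp_g)\,\d x_1
=4\iiint\big|\partial_{x_1}\big(f(x_1,x')\bar g(x_1,y')\big)\big|^2\,\d x_1\d x'\d y'.
$$
The product on the right has $x_1$-frequencies of size at least $N/(32d)$. Therefore
$$
\int_J\!\int\rho_f\rho_g\,\d x_1\d t\lesssim N^{-1}[f]_{N,J}^2[g]_{k,J}^2.
$$
We conclude by Bernstein's inequality,
$\sup_{x'}|g|^2\lesssim k^{d-1}\rho_g\leq k^{2s-1}\rho_g$.
\end{proof}

\subsection{First order perturbations}
We measure source terms by
$$
\|F\|_{*}=\sup\Big\{\int_J\!\int|F||\varphi|:\ \varphi\text{ an $(N,1)$-wave},\
[\varphi]_{N,J}\leq1\Big\}.
$$
The following proposition is stated for the direction $\iota=1$; the other directions
are identical. It is what allows us to deal with large data, since $K_0$ need not
be small.

\begin{proposition}\label{lin}
Let $b=(b_1,\dots,b_d)$ be Hermitian matrices depending on $(t,x)$, with
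\begin{equation}\label{bhyp}
\int\sup_{t,x'}|b|\,\d x_1\leq K_0,\qquad \|b\|_{L^\infty}\leq\frac N{16d},\qquad
|J|\,\|\nabla b\|_{L^\infty}\leq1 .
\end{equation}
If $g\in W^{1,1}(J;L^2)$ has spectrum in $\Sigma_N^1(4)$ and $\LL g=b_j\partial_jg+F$, then
$$
[g]_{N,J}\leq C(K_0)\big(\|g(t_J)\|_{L^2}+\|F\|_*\big).
$$
\end{proposition}

\begin{proof}
Put $\rho=[g]_{N,J}$, $D=\|g(t_J)\|_{L^2}+\|F\|_*$ and $\Theta^2=D^2+\rho D$. Since $g$ is
a wave, $\iint (W_N|g|)|F|\lesssim\rho D$. For a weight $w=w(x_1)$,
\begin{equation}\label{weighted}
\begin{split}
\frac{\d}{\d t}\int w|g|^2={}&2\int w'\,\mathrm{Im}\langle\partial_1g,g\rangle
-\int\langle\partial_j(wb_j)g,g\rangle\\
&+2\,\mathrm{Re}\int w\langle F,g\rangle .
\end{split}
\end{equation}
With $w=1$, Gronwall's lemma gives $\|g\|_{L^\infty L^2}\lesssim\Theta$.

We next prove the local smoothing estimate
\begin{equation}\label{ls}
\|g\|_{\rm ls}:=N^{\frac12}\sup_{x_1}\|g(\cdot,x_1,\cdot)\|_{L^2_{t,x'}}\lesssim\Theta .
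\end{equation}
Write $g=g_++g_-$ according to the sign of $\xi_1$. Then $g_\pm=T_\pm g$ for multipliers
$T_\pm$ at scale $N$. The function $g_\pm$ solves the same equation as $g$, with source
$T_\pm F+[T_\pm,b_j]\partial_jg$, and the commutator has $L^1L^2$ norm $O(\Theta)$. Fix a
real Schwartz function $\gamma$, with $\gamma\geq1$ on $[-1,1]$ and spectrum in
$\{|\xi|\leq 1/(32d)\}$. Given $a\in\R$, let $\gamma_a=\gamma(N(x_1-a))$, and apply
\eqref{weighted} to $g_\pm$ with the bounded weight $w=\int_{-\infty}^{x_1}N\gamma_a^2$.
By Plancherel's theorem,
$$
\pm2\int w'\,\mathrm{Im}\langle\partial_1g_\pm,g_\pm\rangle
=\pm2N\,\mathrm{Im}\int\langle\partial_1(\gamma_ag_\pm),\gamma_ag_\pm\rangle
\geq\frac{N^2}{8d}\|\gamma_ag_\pm\|_{L^2}^2 .
$$
This absorbs the term containing $w'b_1$, and all other terms contribute $O(\Theta^2)$.
Thus $N^2\int_J\int_{|x_1-a|\leq1/N}|g|^2\lesssim\Theta^2$ for every $a$. As
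$|g|\lesssim W_N|g|$, we obtain \eqref{ls}. The same computation, with $b=0$, shows that
$\|\varphi\|_{\rm ls}\lesssim[\varphi]_{N,J}$ for every $(N,1)$-wave $\varphi$.

By the first assumption in \eqref{bhyp}, we have
$\iint|b||\nabla g||\phi|\lesssim\|g\|_{\rm ls}\|\phi\|_{\rm ls}$ for any $\phi$.
Taking first $\phi=W_N|g|$, and then a wave for $\phi$, we find
$$
\iint (W_N|g|)|\LL g|\lesssim\Theta^2,\qquad \|\LL g\|_*\lesssim\Theta .
$$
Finally, let $G,\varphi$ be as in Lemma \ref{dual}, with a symbol equal to $1$ on
$\Sigma_N^1(4)$. Then
$$
\Big|\iint\langle g,G\rangle\Big|=\Big|\iint\langle g,\LL\varphi\rangle\Big|
\lesssim\|g(t_J)\|_{L^2}+\|\LL g\|_*\lesssim\Theta,
$$
so that $\|g\|_{S_N}\lesssim\Theta$. We have shown that $\rho^2\lesssim D^2+\rho D$, and
$\rho$ is finite.
\end{proof}

\section{Weak solutions in a moving frame}\label{s3}

\subsection{Weak formulation of \eqref{P}}\label{ss31}
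We embed $\X$ isometrically in $\R^m$, with second fundamental form $\II$ and nearest point
projection $\pi$. For $p\in\X$, let $\Pi_p$ be the orthogonal projection onto $T_p\X$, and
let $\Pi_p^\perp=1-\Pi_p$. We regard $\J(p)$ as a matrix which vanishes on normal vectors.
Since $\J$ is parallel, the first line of \eqref{P} is equivalent to
\begin{equation}\label{weak}
\partial_tu=\partial_j\big(\J(u)\partial_ju\big)-\II(u)\big(\partial_ju,\J(u)\partial_ju\big).
\end{equation}

\begin{definition}
A \emph{weak solution} on $I$ is a map $u:I\times\R^d\to\X$, with
$\nabla u\in L^\infty(I;L^2)$, which satisfies \eqref{weak} in the sense of distributions.
\end{definition}

For such a map, $\partial_tu_{\leq\lambda}\in L^\infty L^2$, and
$\|u_{>\lambda}\|_{L^\infty L^2}=O(\lambda^{-1})$. After a change on a null set of times,
$t\mapsto u(t)-u(t_0)$ is therefore continuous in $L^2$. We always use this representative.

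Until the end of Section \ref{s4}, $u$ is a weak solution on a compact interval $I$. We write
$$
y_1=|\nabla u_{\leq1}|,\qquad y_k=|u_k|\ \ (k\geq2),\qquad
\omega_k=\min\{1,k/\Lambda\}^{\delta/2},
$$
and we assume that, for every $t\in I$,
\begin{equation}\label{H}\tag{H}
\begin{gathered}
\|\nabla u(t)\|_{H^{s-1}}\leq K,\qquad
\|\nabla u_{\leq1}(t)\|_{L^\infty}+\|u_{>1}(t)\|_{H^s}\leq\eps_0,\\
\sum_k\omega_k^2k^{2s}\|y_k(t)\|_{L^2}^2\leq\eps^2,\qquad |I|\leq T_0 .
\end{gathered}
\end{equation}
The parameters are chosen in the following order. The number $\eps_0$ is small and depends
only on $d,s,\X$. The bound $K$ is arbitrary. The number $\eps$ is small, depending also on
$K$. The frequency $\Lambda\geq\eps^{-1}$ is arbitrary, and $T_0$ is small, depending on all
of the above.

From now on, implicit constants depend only on $d,s,\X,K$. Constants which also depend on
$\Lambda$ are denoted by $C_\Lambda$. Only finitely many of them occur, and $T_0$ is so small
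that $C_\Lambda T_0\leq\eps^2$ for each one.

\subsection{Pointwise bounds for nonlinear terms}
By Bernstein's inequality and \eqref{H},
\begin{equation}\label{sup}
\|y_k\|_{L^\infty}\lesssim\min\{1,\eps/\omega_k\}.
\end{equation}
Given $N\geq2$, we set $\ell=u_{\leq N}$ and $h=u_{>N}$, and introduce the majorants
\begin{gather*}
H=|h|+N^{-1}|\nabla h|,\qquad z_N=\sum_{k\leq N}\Big(\frac kN\Big)^LW_ky_k,\\
o_N=\sum_{k\leq N}\frac kN\,W_ky_k,\qquad \Omega_N=o_N+W_N|h| .
\end{gather*}
The last function controls the oscillation of $u$ at the scale $N^{-1}$. We have
$z_N\leq o_N\leq\Omega_N\lesssim1$, and $\Omega_N\lesssim\eps$ if $N>\Lambda$.

For $\lambda\geq2$, the average of $|u(y)-u_{\leq\lambda}(x)|$ over the ball
$|y-x|\leq\lambda^{-1}$ is at most
$$
C\lambda^{-1}\|\nabla u_{\leq\lambda}\|_{L^\infty}+C\lambda^{d/2}\|u_{>\lambda}\|_{L^2}
\leq C\eps_0,
$$
with $C$ independent of $K$. Hence the map $U_\lambda=\pi(u_{\leq\lambda})$ is well defined.
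It is smooth in $(\lambda,x)$, and its derivatives in these variables are Lipschitz in $t$.
The same average shows that $|\ell-U_N|\lesssim\Omega_N$, and so
\begin{equation}\label{osc}
|\ell(y)-U_N(x)|\lesssim\langle N(x-y)\rangle^{d+2}\,\Omega_N(x).
\end{equation}

\begin{lemma}\label{point}
Fix $(t,x)$ and let $p=U_N(t,x)$. Let $a,a'\in\{0,1,2\}$, with $1\leq a+a'\leq3$. Let $\Phi$
belong to a bounded subset of $C^\infty(\X)$ and satisfy $|\Phi(p')|\lesssim|p'-p|^a$. Denote
by $G(u)$ the product of $\Phi(u)$ and $a'$ components of $N^{-1}\nabla u$. If $T$ is a
multiplier at scale $N$ whose symbol vanishes for $|\xi|<N/2$, then at the point $(t,x)$
$$
|TG(u)|\lesssim\Omega_N^{a+a'-1}(z_N+W_NH)+
\begin{cases}
0,& a+a'=1,\\
W_N(H^2),& a+a'=2,\\
\Omega_NW_N(H^2)+W_N(|h|H^2),& a+a'=3.
\end{cases}
$$
If $a'=0$, one may replace $H$ by $|h|$.
\end{lemma}

\begin{proof}
Extend $\Phi$ to $\R^m$ by composing with $\pi$ and cutting off; this preserves the order of
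vanishing. Put $\zeta=|\ell-p|+N^{-1}|\nabla\ell|$. By the mean value theorem,
$|G(u)-G(\ell)|$ is bounded in the three cases by a constant times
$$
H,\qquad \zeta H+H^2,\qquad \zeta^2H+\zeta H^2+|h|H^2,
$$
with $|h|$ in place of $H$ if $a'=0$. In view of \eqref{osc} and of the rapid decay of the
kernel of $T$, this contribution is acceptable.

Next, $TG(\ell)$ is a sum of multipliers at scale $N$ applied to the components of
$N^{-L-2}\nabla^{L+2}G(\ell)$. By the chain rule, these are bounded by a sum of terms
$$
|\ell-p|^{n_0}\prod_{i=1}^{n}N^{-a_i}|\nabla^{a_i}\ell|,\qquad a_i\geq1,\quad
\sum_i a_i\geq L+2,\quad n_0+n\geq a+a'.
$$
Use $N^{-a_i}|\nabla^{a_i}\ell|\lesssim\sum_{k_i\leq N}(k_i/N)^{a_i}W_{k_i}y_{k_i}$, and number
the factors so that $k_1$ is the largest frequency. Then
$$
\prod_i\Big(\frac{k_i}N\Big)^{a_i}\leq\Big(\frac{k_1}N\Big)^L
\prod_{2\leq i\leq\min\{n,3\}}\frac{k_i}N\ \prod_{4\leq i\leq n}\frac{k_i}{k_1}.
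$$
We sum over $k_i$, $i\geq4$, by means of \eqref{sup}. The product is thus bounded by a constant
times $z_No_N^{\min\{n-1,2\}}$, and $|TG(\ell)|\lesssim\Omega_N^{a+a'-1}z_N$.
\end{proof}

Applying the lemma to \eqref{weak} with $a=0$, and using Young's inequality for $W_N(H^2)$,
we get the rough bounds
\begin{equation}\label{rough}
\|\partial_tu_N\|_{L^\infty L^2}\lesssim N^{2-s},\qquad
\|\partial_t u_{\leq2}\|_{L^\infty L^2}\lesssim1 ;
\end{equation}
the second one follows directly from \eqref{weak}.

\subsection{Construction of the frames}
A unitary frame along $U=U_\lambda(t,x)$ will be represented by the complex matrix $E$ which
sends a vector to the coordinates of its tangential part. Thus $E\J(U)=iE$ and
$|EX|=|\Pi_UX|$. For $\alpha\in\{\lambda,t,x_1,\dots,x_d\}$,
\begin{equation}\label{dE}
\partial_\alpha E=-A_\alpha E+E\,\partial_\alpha\Pi_U ,
\end{equation}
where the connection matrices $A_\alpha$ are skew-Hermitian and the last term vanishes on
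tangent vectors. Moreover,
$$
\mathcal F_{\alpha\alpha'}=\partial_\alpha A_{\alpha'}-\partial_{\alpha'}A_\alpha
+[A_\alpha,A_{\alpha'}]
$$
is the matrix of the curvature tensor of $\X$ evaluated at
$(\partial_\alpha U,\partial_{\alpha'}U)$. We write $A$ for the spatial part of the connection.

We use one frame for each direction $\iota$, and describe the case $\iota=1$. Choose a unitary
basis at $(\lambda,t,x)=(2,t_0,0)$, with $t_0\in I$. Extend it by parallel transport in the
variables $t,x_1,x_2,\dots,x_d,\lambda$, in this order. Then $A_\lambda=0$, and
$\partial_\lambda A_\alpha=\mathcal F_{\lambda\alpha}$. For $k\geq4$, let
$$
\eta_k=W_k(y_{k/2}+y_k+y_{2k}),\qquad D_k=k\,W_k|\nabla u|+W_k(|\nabla u|^2).
$$

\begin{lemma}\label{frames}
We have
\begin{gather}
|A(\lambda)|\lesssim\eps\max\{\lambda,\Lambda\},\qquad
|A_t(\lambda)|+|\nabla A(\lambda)|\leq C_\Lambda\lambda^2,\label{A1}\\
\int\sup_{t,x'}|A(\Lambda)|\,\d x_1\lesssim1.\label{A2}
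\end{gather}
If $N>\Lambda$, the difference $B_\alpha=A_\alpha(N)-A_\alpha(\Lambda)$ satisfies
\begin{equation}\label{A3}
N|B|+|B_t|+|\nabla B|\lesssim V_N:=\sum_{\Lambda<k\leq N}\eta_k\,(Nk\,o_{2k}+D_k).
\end{equation}
\end{lemma}

\begin{proof}
Let first $\lambda=2$. By construction, $A_\alpha(t,x)$ is the sum, over the variables $x_j$
which come after $\alpha$ in the above list, of
$$
\int_0^{x_j}\mathcal F_{j\alpha}(t,x_1,\dots,x_{j-1},y,0,\dots,0)\,\d y .
$$
If $\alpha$ is a space variable, all these paths lie in the hyperplane where $x_1$ is fixed.
By \eqref{rough} and Sobolev's inequality, the sums over the unit cubes $Q$ of a lattice
$$
\sum_Q\sup_{I\times Q}\big(|\nabla U_2|^2+|\nabla^2U_2|^2\big),\qquad
\sum_Q\sup_Q|\partial_tU_2(t)|^2
$$
are bounded. It follows that $A(2)$, $A_t(2)$, $\nabla A(2)$ and
$\int\sup_{t,x'}|A(2)|\,\d x_1$ are bounded.

Let now $k/2\leq\lambda\leq k$, with $k\geq4$. From the definition of $U_\lambda$ and
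from \eqref{weak},
\begin{equation}\label{dU}
\begin{gathered}
\lambda|\partial_\lambda U|+|\nabla\partial_\lambda U|\lesssim\eta_k,\qquad
|\nabla U|\lesssim k\,o_{2k},\\
k|\nabla U|+|\nabla^2U|+|\partial_tU|\lesssim D_k\lesssim k^2 .
\end{gathered}
\end{equation}
The increment of $A$ on this range of $\lambda$ is $O(k\eta_ko_{2k})$, and \eqref{sup} gives
the first bound in \eqref{A1}. The increments of $A_t$ and $\nabla A$ are
$O\big((1+\Lambda/k)\eta_kD_k\big)$. This proves \eqref{A1} and \eqref{A3}.

For \eqref{A2}, Bernstein's inequality in $x'$ and \eqref{rough} give
$$
\big\|\sup_{t,x'}y_k\big\|_{L^2(\d x_1)}\lesssim k^{-\frac12}a_k,\qquad
a_k=k^s\|y_k(t_0)\|_{L^2}+k^2|I| .
$$
Since $T_0$ is small, $\sum_{k\leq2\Lambda}a_k^2\lesssim1$. Consequently
$$
\int\sup_{t,x'}|A(\Lambda)-A(2)|\,\d x_1\lesssim
\sum_{k,l\leq2\Lambda,\ l\leq4k}\Big(\frac lk\Big)^{\frac12}a_ka_l\lesssim1.\qedhere
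$$
\end{proof}

\subsection{The equation of a dyadic piece}
For $N\geq2$, a smooth partition of unity gives $u_N=\sum_{\iota}P_N^\iota u$. Here each
$P_N^\iota$ is a multiplier at scale $N$, with a real even symbol supported in
$\Sigma^\iota_N(2)\cap\{|\xi|\geq N/2\}$, and $|P_N^\iota u|\lesssim W_Ny_N$. Let $Q_N^\iota$
be a multiplier at scale $N$, supported in $\Sigma_N^\iota(4)$ and equal to $1$ on
$\Sigma_N^\iota(2)$. With $E_N^\iota$ the frame of direction $\iota$ at $\lambda=N$, we define
$$
g_N^\iota=
\begin{cases}
P_N^\iota u, & 2\leq N\leq\Lambda,\\
Q_N^\iota\big(E_N^\iota P_N^\iota u\big), & N>\Lambda,
\end{cases}
\qquad g_1^\iota=\partial_\iota u_{\leq1},\qquad |g_N|=\sum_\iota|g_N^\iota| .
$$

\begin{lemma}\label{eqn}
Let $\kappa_0(N,M)=(M/N)^L$ if $M\leq N$, and $\kappa_0(N,M)=\log(2M/N)$ if $M>N$. For every $N$,
\begin{equation}\label{recover}
y_N\lesssim|g_N|+\eps\sum_M\kappa_0(N,M)\,W_{\min\{M,N\}}y_M .
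\end{equation}
If $N>\Lambda$, then $g=g_N^1$ solves $\LL g=b_j\partial_jg+F$, with $b_j=2iA_j(\Lambda)$ and
\begin{equation}\label{F}
|F|\lesssim W_N\big(N^2\mathcal C_N+(C_\Lambda+V_N)W_Ny_N\big),
\end{equation}
where
$$
\mathcal C_N=\Omega_N^2(z_N+W_NH)+\Omega_NW_N(H^2)+W_N(|h|H^2)+(W_NH)\,W_N(|h|^2).
$$
The same holds in the other directions.
\end{lemma}

\begin{proof}
There is nothing to prove for $N\leq\Lambda$. Let $N>\Lambda$, and put $U=U_N$, $E=E_N^1$,
$v=P_N^1u$ and $f=Ev$. We have $|v|+N^{-1}|\nabla v|\lesssim W_Ny_N$ and
$N|\nabla U|+|\nabla^2U|\lesssim N^2o_N$. By \eqref{dE} and \eqref{A1}, we also have
$|\nabla E|\lesssim\eps N$.

Fix $(t,x)$ and let $p=U(t,x)$. The function $p'\mapsto\Pi_p^\perp(p'-p)$ vanishes to second
order at $p$ on $\X$. Lemma \ref{point} gives
\begin{equation}\label{normal}
\nu:=|\Pi_U^\perp v|+N^{-1}|\Pi_U^\perp\nabla v|\lesssim\Omega_N(z_N+W_N|h|)+W_N(|h|^2).
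\end{equation}
Now $\Omega_N\lesssim\eps$, and $|h|^2\lesssim\eps\sum_{M>N}\log(2M/N)\,y_M$ by \eqref{sup}.
Moreover, $|f-g|=|[E,Q_N^1]v|\lesssim\eps W_Ny_N$. Since $|v|\leq|f|+\nu$, we obtain
\eqref{recover}.

Keeping $p$ fixed, we deduce from \eqref{weak} that
\begin{equation}\label{frozen}
\Pi_p\partial_tu-\J(p)\Delta u=\partial_j\big(\Phi(u)\partial_ju\big)
-\Pi_p\II(u)(\partial_ju,\J(u)\partial_ju),
\end{equation}
where $\Phi(p')=(\Pi_p\J(p')-\J(p))\Pi_{p'}$. Both $\Pi_p\II$ and $\Phi$ vanish at $p$. The
K\"ahler condition implies that $\d\Phi$ vanishes there as well. Indeed, let $Y_0\in\R^m$ and
$Y(p')=\Pi_{p'}Y_0$. The derivative of $\Phi Y_0$ at $p$ in a tangent direction $X$ is
$\nabla_X(\J Y)-\J\nabla_XY=0$. We apply $P_N^1$ to \eqref{frozen}, and use Lemma \ref{point}
with $(a,a')=(2,1)$ and $(1,2)$. The result is
$$
|E\partial_tv-iE\Delta v|\lesssim N^2\mathcal C_N .
$$

The other terms in $\LL f$ are $(\partial_tE)v-2i(\partial_jE)\partial_jv-i(\Delta E)v$. We
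expand them by \eqref{dE}. Differentiating the identity $\Pi_U(\partial_j\Pi_U)\Pi_U=0$, we see
that $\Pi_U(\Delta\Pi_U)\Pi_U=O(|\nabla U|^2)$. Hence, with $A=A(N)$,
\begin{align*}
|\LL f-2iA_j\partial_jf|\lesssim{}& N^2\mathcal C_N
+\big(|A_t|+|\nabla A|+|A|^2+|\nabla U|^2\big)|v|\\
&+\big(|\partial_tU|+N|\nabla U|+|\nabla^2U|\big)\nu .
\end{align*}
The coefficient of $\nu$ is at most $CD_N\lesssim N^2(o_N+W_NH+W_N(H^2))$. By \eqref{normal},
together with $z_N\leq\Omega_N$, $\nu\lesssim\Omega_N$ and $(W_NH)^2\lesssim W_N(H^2)$, the last
line is $O(N^2\mathcal C_N)$. So is $|\nabla U|^2|v|$. In the remaining terms we write
$A=A(\Lambda)+B$ and use Lemma \ref{frames}, noting that $|B|^2\lesssim N|B|$. This gives
$$
|\LL f-b_j\partial_jf|\lesssim N^2\mathcal C_N+(C_\Lambda+V_N)W_Ny_N .
$$
It remains to apply $Q_N^1$. The commutator $[Q_N^1,b_j]\partial_jf$ is bounded by
$C_\Lambda W_Ny_N$.
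\end{proof}

\section{The dispersive estimate for weak solutions}\label{s4}

\begin{proposition}\label{main}
If $u$ is a weak solution on $I$ satisfying \eqref{H}, then
$$
\sum_{N>\Lambda}\Big(N^{2s}\|u_N\|^2_{L^\infty(I;L^2)}
+\|\nabla u_N\|^2_{L^2(I;L^\infty)}\Big)\lesssim\eps^2 .
$$
\end{proposition}

The proof occupies this section. For a compact interval $J\subset I$ and $\tau>0$, we set
\begin{gather*}
e_N(J)=N^s\sum_\iota[g_N^\iota]_{N,J},\\
X(\tau)^2=\sup\Big\{\sum_{k\leq N_*}\omega_k^2e_k(J)^2:\ N_*\geq\Lambda,\ J\subset I,\
|J|\leq\tau N_*^{-2}\Big\},
\end{gather*}
where $N_*$ is a power of two. Cutting $J$ in half, we see that
\begin{equation}\label{doubling}
X(2\tau)\lesssim X(\tau).
\end{equation}
We shall prove that $X(\tau)\lesssim\eps$ for every $\tau$.

\subsection{Short intervals}
By \eqref{rough}, \eqref{dE}, \eqref{A1} and \eqref{dU}, both $\partial_tg_k^\iota$ and
$\LL g_k^\iota$ are bounded in $L^\infty L^2$ by $C_\Lambda k^{2-s}$. Together with Bernstein's
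inequality, this yields
\begin{equation}\label{short}
e_k(J)^2\lesssim k^{2s}\|y_k(t_J)\|_{L^2}^2+C_\Lambda k^2|J|\qquad\text{if }|J|\leq k^{-2}.
\end{equation}
Summing in $k$ and using \eqref{H}, we find $\tau_0>0$ such that
\begin{equation}\label{start}
X(\tau_0)\lesssim\eps,\qquad \sum_{k\leq\Lambda}\omega_k^2e_k(I)^2\lesssim\eps^2 .
\end{equation}

\subsection{From the waves to the map}
In this subsection and the next, we fix $\tau$ with $X:=X(\tau)\leq1$, a frequency
$N_*\geq\Lambda$, and an interval $J\subset I$ with $|J|\leq\tau N_*^{-2}$. Space-time norms are
taken on $J\times\R^d$, and no constant depends on $\tau$, $N_*$ or $J$. Define
$$
e_M=\begin{cases}e_M(J),&M\leq N_*,\\ X,&M>N_*,\end{cases}\qquad
c_N=\sum_M\min\Big\{\frac MN,\frac NM\Big\}^\delta e_M ,
$$
and let $n_M=\max\{1,M/N_*\}$. By Young's inequality for sequences,
\begin{equation}\label{env}
\sum_{\Lambda<N\leq N_*}c_N^2\lesssim X^2;\qquad\text{moreover}\quad
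c_M\leq\max\Big\{\frac MN,\frac NM\Big\}^\delta c_N .
\end{equation}

\begin{lemma}\label{transfer}
Let $\varphi$ be an $(N,\iota)$-wave, with $N\leq N_*$ and $[\varphi]_{N,J}\leq1$. For all $k$
and $M$, and uniformly under translations of each factor,
\begin{gather}
\|y_M\|_{L^\infty L^2}\lesssim M^{-s}c_M,\qquad
M^\beta\|y_M\|_{L^2L^r}+\|y_M\|_{L^2L^\infty}\lesssim M^{-1}n_Mc_M,\label{E1}\\
\|y_ky_M\|_{L^2L^2}\lesssim k^{-\frac12}M^{-\frac12-s}n_Mc_kc_M,\qquad
\|y_k\varphi\|_{L^2L^2}\lesssim k^{-\frac12}N^{-\frac12}c_k .\label{E2}
\end{gather}
\end{lemma}

\begin{proof}
We first check these bounds with $|g|,e$ in place of $y,c$. If $M>N_*$, we cut $J$ into
$n_M^2$ intervals $J'$ of length at most $\tau M^{-2}$. By the definition of $X$, we have
$e_k(J')\leq e_k$ for all $k\leq M$. Summing over the intervals $J'$ gives \eqref{E1}, and
Lemma \ref{bil} gives the first bound in \eqref{E2} for $k\leq M$ (when $k=M=1$ we use
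\eqref{L2Linf}). The case $k>M$ follows by exchanging the factors, because $M^{-s}n_M$ is
decreasing in $M$. The second bound in \eqref{E2} is obtained in the same way.

Let now $\tn{\cdot}$ be a seminorm which is monotone on nonnegative functions and invariant
under translations in $x$. Assume that $\sum_MM^\delta\tn{y_M}<\infty$. Put
$\kappa(N,M)=(M/N)^{L-1}$ if $M\leq N$, and $\kappa(N,M)=(M/N)^\delta$ if $M>N$. Then
$$
\sum_M\kappa(N,M)\kappa_0(M,M')\lesssim\kappa(N,M').
$$
We take the seminorm of \eqref{recover} and sum against $\kappa$. For $\eps$ small the last term
is absorbed, and we are left with
\begin{equation}\label{absorb}
\tn{y_N}\lesssim\sum_M\kappa(N,M)\,\tn{\,|g_M|\,} .
\end{equation}
This applies to the norms of $L^\infty L^2$ and $L^2L^r$, since \eqref{H} gives
$\|y_M\|_{L^\infty L^r}\lesssim M^{-\beta}$. As $\beta\geq2\delta$, we obtain \eqref{E1}; the
$L^2L^\infty$ bound follows by Bernstein's inequality. Inequality \eqref{absorb} also applies to
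$$
\tn{\phi}=\sup_{a\in\R^d}\|\phi\,\psi(\cdot,\cdot-a)\|_{L^2L^2},
$$
for any bounded $\psi$. The choice $\psi=|\varphi|$ gives the second bound in \eqref{E2}. For the
first one we take $\psi=|g_M|$, and then $\psi=y_k$.
\end{proof}

\subsection{Estimate of the source term}

\begin{lemma}\label{source}
If $\Lambda<N\leq N_*$, the function $F$ of Lemma \ref{eqn} satisfies
$\|F\|_*\lesssim(\eps+X)N^{-s}c_N$.
\end{lemma}

\begin{proof}
Write $c=c_N$, so that $c\lesssim X\leq1$, and let $\varphi$ be as in Lemma \ref{transfer}. Since
translates of waves are waves, we may disregard the outer operator $W_N$ in \eqref{F}. We shall
use repeatedly \eqref{env} and the bound $n_M\leq M/N$ for $M>N$. The term with $C_\Lambda$
contributes at most $C_\Lambda|J|N^{-s}c\lesssim\eps N^{-s}c$.

\vskip1mm\noindent\textsc{Step 1. Three high frequencies.}
By \eqref{E1} and Bernstein's inequality, since $s-1-\beta/2>\delta$,
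\begin{equation}\label{hH}
\begin{gathered}
N^\beta\|h\|_{L^2L^r}+\big\|W_N|h|\big\|_{L^2L^\infty}\lesssim N^{-1}c,\\
\|z_N\|_{L^\infty L^2}+\|H\|_{L^\infty L^2}+N^{-\beta/2}\|H\|_{L^\infty L^{2r'}}\lesssim N^{-s}c .
\end{gathered}
\end{equation}
The last two terms of $\mathcal C_N$ therefore have $L^2L^1$ norm $O(N^{-1-2s}c^3)$. By
\eqref{L2Linf}, their contribution to $\iint N^2\mathcal C_N|\varphi|$ is $O(N^{-s}c^3)$.

\vskip1mm\noindent\textsc{Step 2. Two high frequencies.}
Let $1/q=1-\theta/2$ and $k\leq N$. We interpolate between
$\|y_k\varphi\|_{L^1L^\infty}\lesssim k^{-1}N^{s-1}c_k$ and \eqref{E2}, and get
$$
\|y_k\varphi\|_{L^qL^{q'}}\lesssim k^{-1}(k/N)^{\theta/2}N^{(s-1)(1-\theta)}c_k .
$$
We sum in $k$, and treat $W_N|h|$ by \eqref{hH}. Doing the same in $L^2L^2$, we obtain
\begin{equation}\label{Ophi}
\|\Omega_N\varphi\|_{L^qL^{q'}}\lesssim N^{-1+(s-1)(1-\theta)}c,\qquad
\|\Omega_N\varphi\|_{L^2L^2}\lesssim N^{-1}c .
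\end{equation}
For $M>N$, interpolation in \eqref{E1} gives
$\|y_M\|_{L^{2q'}L^{2q}}\lesssim M^{-s(1-\theta/2)}N^{-\theta/2}c_M$. Since
$s(1-\theta/2)-1\geq\sigma/2$, it follows that
$$
\|H\|_{L^{2q'}L^{2q}}\lesssim N^{-s+(s-1)\theta/2}c .
$$
By H\"older's inequality, $\iint N^2\Omega_NW_N(H^2)|\varphi|\lesssim N^{-s}c^3$.

\vskip1mm\noindent\textsc{Step 3. The remaining cubic term.}
For $k\leq N<M$, we estimate $y_ky_M$ either by \eqref{E1} or by \eqref{E2}:
$$
\frac kN\,\frac MN\,\|y_ky_M\|_{L^2L^2}\lesssim N^{-1-s}\Big(\frac NM\Big)^{s-1}
\min\Big\{1,\frac{kM}{N^2}\Big\}^{\frac12}c_kc_M .
$$
Replacing the exponent $\frac12$ by $\frac\theta2$, we can sum in $k$ and $M$. This bounds
$o_NW_NH$. The product $o_Nz_N$ is estimated directly by \eqref{E2}, and the terms containing
$W_N|h|$ by \eqref{hH}. Altogether,
$$
\|\Omega_N(z_N+W_NH)\|_{L^2L^2}\lesssim N^{-1-s}c^2 .
$$
With \eqref{Ophi} and Steps 1 and 2, this proves $\iint N^2\mathcal C_N|\varphi|\lesssim N^{-s}c^3$.

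\vskip1mm\noindent\textsc{Step 4. The connection.}
Let $\Lambda<k\leq N$. By \eqref{E2},
\begin{equation}\label{eta}
\|\eta_k\varphi\|_{L^2L^2}\lesssim k^{-\frac12}N^{-\frac12}c_k,\qquad
\|k\,o_{2k}W_Ny_N\|_{L^2L^2}\lesssim k^{\frac12}N^{-\frac12-s}c_kc .
\end{equation}
We claim that
\begin{equation}\label{Dk}
\|D_kW_Ny_N\|_{L^2L^2}\lesssim k(N/k)^\delta N^{-s}c .
\end{equation}
Write $\nabla u=\nabla\ell+\nabla h$ in the definition of $D_k$. For $kW_k|\nabla\ell|$ we sum
\eqref{E2}. For the terms containing $\nabla h$, we combine
$\|y_N\|_{L^2L^\infty}\lesssim N^{-1}c$ with
$$
\big\|kW_k|\nabla h|+W_k(|\nabla h|^2)\big\|_{L^\infty L^2}
\lesssim kN^{1-s}+k^{d/2}N^{2-2s}\lesssim kN^{1-s}.
$$
Finally, $l\|W_kW_ly_l\|_{L^\infty}\lesssim\min\{l,k^sl^{1-s}\}$, and therefore
\begin{align*}
\big\|W_k(|\nabla\ell|^2)\big\|_{L^2L^\infty}
&\lesssim\sum_{l\leq M\leq N}M\|y_M\|_{L^2L^\infty}\min\{l,k^sl^{1-s}\}\\
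&\lesssim\sum_{M\leq N}\min\{M,k\}\,c_M\lesssim k(N/k)^\delta .
\end{align*}
Together with $\|y_N\|_{L^\infty L^2}\lesssim N^{-s}c$, this proves \eqref{Dk}. From
\eqref{eta}, \eqref{Dk} and \eqref{env},
$$
\iint V_N(W_Ny_N)|\varphi|\lesssim N^{-s}c\sum_{\Lambda<k\leq N}
\Big(c_k^2+\Big(\frac kN\Big)^{\frac12-\delta}c_k\Big)\lesssim XN^{-s}c .\qedhere
$$
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{main}}
By Lemma \ref{frames}, the matrices $b_j=2iA_j(\Lambda)$ satisfy \eqref{bhyp} for $N>\Lambda$,
with $K_0\lesssim1$. Proposition \ref{lin} and Lemma \ref{source}, applied in each direction, give
$$
e_N(J)\lesssim N^s\|y_N(t_J)\|_{L^2}+(\eps+X)c_N,\qquad\Lambda<N\leq N_* .
$$
We square and sum, use \eqref{H}, \eqref{start} and \eqref{env}, and take the supremum over
$N_*$ and $J$. We obtain a constant $C_0$, depending only on $d,s,\X,K$, such that
$X(\tau_0)\leq C_0\eps$ and
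\begin{equation}\label{boot}
X(\tau)\leq C_0\eps+C_0\big(\eps+X(\tau)\big)X(\tau)\qquad\text{whenever }X(\tau)\leq1 .
\end{equation}
Suppose that $X(\tau)\leq2C_0\eps$. By \eqref{doubling}, $X(2\tau)\lesssim\eps$. If $\eps$ is
small, \eqref{boot} applies at $2\tau$ and improves this to $X(2\tau)\leq2C_0\eps$. By induction,
$X(\tau)\leq2C_0\eps$ for all $\tau$.

We may thus take $J=I$ in Lemma \ref{transfer}, for any $N_*$. By \eqref{E1} and \eqref{env}, the
partial sums up to $N_*$ of the series in Proposition \ref{main} are $O(\eps^2)$, uniformly in
$N_*$.\qed

\section{Main results}\label{s5}

Let $d\geq2$, let $\X$ be any compact K\"ahler manifold, and let $I$ be a compact interval. We
consider the following conditions on a weak solution $u$ on $I$:
\begin{itemize}
\item[$(a)$] $d\geq3$ and $\nabla u\in C(I;H^{d/2-1})$;
\item[$(b)$] $d\geq3$ and $\|\nabla u\|_{L^\infty(I;\dot H^{d/2-1})}\leq\eps_1$;
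\item[$(c)$] $\nabla u\in L^\infty(I;H^{s-1})$ for some $s>d/2$.
\end{itemize}
Here $\eps_1>0$ is a constant, fixed in the next proof, which depends only on $d$ and $\X$.

\begin{theorem}\label{ThReg}
A weak solution which satisfies $(a)$, $(b)$ or $(c)$ obeys
\begin{equation}\label{sq}
\sum_{N\geq2}\|\nabla u_N\|_{L^2(I;L^\infty)}^2<\infty,
\end{equation}
as well as \eqref{log}. Moreover, $(b)$ implies $(a)$.
\end{theorem}

\begin{proof}
The conclusions are unchanged by a dyadic rescaling of $u$. In case $(c)$, we interpolate with
the continuity in $L^2$ and lower $s$. In both cases $(a)$ and $(c)$, we may then assume that
$s$ is as in the preceding sections and that the set $\{\nabla u(t):t\in I\}$ is compact in
$H^{s-1}$. As $\lambda\to\infty$,
$$
\lambda^{-1}\|\nabla u_{\leq\lambda}(t)\|_{L^\infty}
+\lambda^{\frac d2-s}\|u_{>\lambda}(t)\|_{\dot H^s}\to0,
$$
uniformly in $t$, because these seminorms are uniformly bounded on $H^{s-1}$ and tend to zero on
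a dense subspace. After replacing $u$ by $u(t/\lambda^2,x/\lambda)$, with $\lambda$ large, the
second condition in \eqref{H} holds. We now fix $K$, and with it $\eps$. By compactness again,
the third condition in \eqref{H} holds if $\Lambda$ is large. We cut $I$ into finitely many
intervals of length at most $T_0$, and Proposition \ref{main} yields \eqref{sq}.

In case $(b)$, we replace $u$ by $u(\lambda^2t,\lambda x)$, with $\lambda$ large. Since $d\geq3$,
this makes $\|\nabla u\|_{L^\infty H^{d/2-1}}\lesssim\eps_1$. If $\eps_1$ is small, \eqref{H}
holds with $K=1$ on all sufficiently short intervals. Proposition \ref{main} gives \eqref{sq}. It
also shows that the Littlewood--Paley series of $\nabla u$ converges in $H^{d/2-1}$ uniformly in
time. Each term is continuous, so $(a)$ holds.

Finally, for $N_0<N$, the Cauchy--Schwarz inequality gives
$$
\|\nabla u_{\leq N}\|_{L^2L^\infty}^2\leq2\|\nabla u_{\leq N_0}\|^2_{L^2L^\infty}
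+2\log_2N\sum_{M>N_0}\|\nabla u_M\|_{L^2L^\infty}^2 .
$$
Since $N_0$ is arbitrary, \eqref{log} follows from \eqref{sq}.
\end{proof}

\begin{theorem}\label{ThUn}
Let $u$ and $v$ be weak solutions of \eqref{P} on $I$, each of which satisfies one of the
conditions $(a)$, $(b)$, $(c)$. If $u(t_0)=v(t_0)$ for some $t_0\in I$, then $u=v$.
\end{theorem}

\begin{proof}
As in \cite{McG}, we compare the two maps along the geodesics which join them. Choose a smooth
function $\rho$ on $\X\times\X$ which is the square of the geodesic distance near the diagonal
and is positive elsewhere. Then $\rho(p,p')\approx|p-p'|^2$. Let $p,p'$ be close, and let $P$ be
the parallel transport along the shortest geodesic from $p$ to $p'$. The second variation
formula gives, for $Z=(Y,Y')\in T_p\X\times T_{p'}\X$,
$$
\mathrm{Hess}\,\rho\,(Z,Z)=2|PY-Y'|^2+O(\rho|Z|^2).
$$
We polarize this identity. Since $P$ commutes with $\J$, and $\J$ is skew-symmetric, the main
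term vanishes on the pair $(Z,\J Z)$, where $\J Z=(\J Y,\J Y')$. Hence
\begin{equation}\label{hess}
|\mathrm{Hess}\,\rho\,(Z,\J Z)|\leq C\rho|Z|^2 .
\end{equation}
Away from the diagonal this holds by compactness.

The pair $w=(u,v)$ is a weak solution with values in $\X\times\X$. It satisfies
\begin{equation}\label{chain}
\partial_t\rho(w)=\partial_j\big(\d\rho(w)\,\J\partial_jw\big)
-\mathrm{Hess}\,\rho\,(\partial_jw,\J\partial_jw)
\end{equation}
in the sense of distributions. To see this, extend $\rho$ smoothly to $\R^{2m}$, mollify
\eqref{weak} in $x$, and multiply by $\nabla\rho$ evaluated at the mollified map. One passes to
the limit using bounded almost everywhere convergence of the maps, convergence in $L^2$ of their
gradients and of $\J\partial_jw$, and convergence in $L^1$ of the quadratic term.

The function $\mathcal Y(t)=\int\rho(w(t))\,\d x$ is finite and continuous, because
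$u-v\in C(I;L^2)$. The flux in \eqref{chain} is $O(|u-v||\nabla w|)$, hence integrable. By
\eqref{hess} and the boundedness of $\rho$, for every $N$,
$$
|\mathcal Y'|\leq C\int\rho(w)|\nabla w|^2
\leq C\|\nabla w_{\leq N}\|_{L^\infty}^2\,\mathcal Y+C\|\nabla w_{>N}\|_{L^2}^2 .
$$
In each of the three cases, the last term is $O(N^{-\gamma})$ for some $\gamma>0$. Since
$\mathcal Y(t_0)=0$, Gronwall's lemma and \eqref{log} give
$$
\sup_{t\in I}\mathcal Y(t)\leq CN^{-\gamma}\exp\big(o(\log N)\big).
$$
Letting $N\to\infty$, we conclude that $\mathcal Y=0$.
\end{proof}

\section{Additional remarks}\label{s6}

\subsection{The range of exponents}\label{ss61}
The exponent in $(a)$ and $(b)$ is the one dictated by scaling. In the plane, condition $(c)$
cannot be extended to $s=1$. Indeed, Merle, Rapha\"el and Rodnianski \cite{MRR} and Perelman
\cite{Per} constructed solutions $u$ with values in $\mathbb S^2$ which concentrate a harmonic map
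at a finite time $T$. The map $-u(T-t,x)$ is a weak solution whose energy for $t>0$ is larger than
that of its initial value. It therefore differs from the weak solution constructed in \cite{SSB}
from the same initial value, which satisfies the energy inequality.

This example is not continuous in the energy norm, and the present article says nothing about
the analogues of $(a)$ and $(b)$ for $d=2$. Our sums over the frequencies $M>N$ in Lemma
\ref{source} converge only because $s>1$.

\subsection{Planar sectors}
Let $\Gamma\subset\R^2$ be an infinite sector of aperture $\pi/n$, with $n\geq1$ an integer.
Consider weak solutions on $\Gamma$ with the Neumann condition; this means that \eqref{weak} is
tested against functions which need not vanish on $\partial\Gamma$. Such a solution extends to a
weak solution on $\R^2$ by successive even reflections. The extension preserves the condition
$\nabla u\in L^\infty(I;H^{s-1})$ for $1<s<\frac32$, since multiplication by the indicator function
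of a sector is then bounded on $H^{s-1}$. By Theorem \ref{ThUn}, these solutions are unique in the
class $\nabla u\in L^\infty(I;H^{s-1}(\Gamma))$, for every $s>1$. Reflection at corners of aperture
$\pi/n$ was used in a similar way by Bardos, Di Plinio and Temam \cite{BDT}, to obtain the endpoint
estimate needed for Yudovich's argument for the Euler equations.

\end{document}
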